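\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{Shock-Free Spinning Sound Waves for the Compressible Euler System in a Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
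We construct smooth irrotational solutions of the isentropic Euler system in a disk with a rigid wall which rotate at a constant angular velocity and never form shocks. Such spinning sound waves were predicted by Maslen and Moore in 1956 from a formal expansion. For every $\gamma>1$ and every angular wave number, we show that they bifurcate from all acoustic modes of sufficiently large radial index, along an uncountable set of amplitudes accumulating at zero. No genericity or nonresonance hypothesis is made. In the rotating frame each wave is a smooth transonic flow close to a circulatory one, and all its sonic points are nonexceptional. The characteristics bounce between the sonic curve and the wall, and the proof rests on controlling their rotation number by the amplitude.
\end{abstract}

\section{Introduction}

This paper is concerned with sound waves of finite amplitude in the unit disk $\mathbb D\subset\mathbb R^2$. The gas obeys the isentropic Euler system with the slip condition,
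\begin{equation}\label{euler}
\begin{cases}
\p_t\rho+\dv(\rho\bu)=0&\text{in }\mathbb R\times\mathbb D,\\
\p_t(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla p=0&\text{in }\mathbb R\times\mathbb D,\\
\bu\cdot\mathbf n=0&\text{on }\mathbb R\times\p\mathbb D,
\end{cases}
\end{equation}
for the density $\rho$ and the velocity $\bu$. The pressure is $p=\rho^\gamma/\gamma$ with $\gamma>1$, so that the sound speed $c$ equals $1$ at the rest state $\rho=1$, $\bu=0$.

Sound waves normally steepen into shocks. For one-dimensional isentropic flows, see Lax \cite{Lax} and Glimm--Lax \cite{GL}. In $\mathbb R^3$, breakdown was proved for a class of data by Sideris \cite{Sid}, and recently for all small, nontrivial, compactly supported irrotational perturbations by Klainerman, Wang, Yang and Yu \cite{KWYY}. However, Maslen and Moore \cite{MM} predicted that the transverse waves in a circular cylinder can have finite amplitude and remain free of shocks. Their argument, like that of Keller and Millman \cite{KM} for waveguides, computes the first terms of a perturbation series. The series contains small divisors, and to our knowledge the existence of these waves has not been proved.

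The closest rigorous results are the following. Temple and Young \cite{TY} constructed time-periodic solutions in one dimension. They need a nonconstant entropy profile satisfying a generic nonresonance condition. The radially symmetric periodic flows of Yu and Zhang \cite{YZ} are driven by periodic boundary data. K\"ubler \cite{K1,K2} obtained rotating waves in a disk for semilinear wave equations, at angular velocities selected by an arithmetic condition. There the characteristics do not depend on the solution, and no steepening occurs.

We prove that the spinning waves of Maslen and Moore exist. Let $\kappa$ be the $k$-th positive zero of $J_m'$, where $J_m$ is the Bessel function, $m\geq1$ is any integer and $k$ is large. Theorem \ref{main} gives $C^\infty$ irrotational solutions of \eqref{euler}, defined for all time, with
\[
\rho=1+\eps J_m(\kappa r)\cos m(\theta-\Omega t)+O(\eps^2)
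\]
in polar coordinates $(r,\theta)$, for uncountably many arbitrarily small $\eps$.

To describe the method, we use the scaling invariance of \eqref{euler} to replace $\mathbb D$ by $D=\{r<R\}$, $R=\kappa/m$. We look for $\bu=\nabla\varphi$ with $\varphi=\psi(r,\theta-\omega t)$. Set
\[
\bw=\nabla\psi-\omega r\be_\theta,\qquad h=\omega\psi_\theta-\tfrac12|\nabla\psi|^2,\qquad \rho=H(h):=(1+(\gamma-1)h)^{\frac1{\gamma-1}}.
\]
The momentum equation holds by Bernoulli's law, and the rest of \eqref{euler} becomes
\begin{equation}\label{pot}
\dv(\rho\bw)=0\ \text{ in }D,\qquad \rho\bw\cdot\be_r=0\ \text{ on }\p D.
\end{equation}
The linearization of \eqref{pot} with respect to $\psi$ is
\begin{equation}\label{lin}
\cL v=\big(\dv(\ba\nabla v),\ \ba\nabla v\cdot\be_r|_{\p D}\big),\qquad \ba=\rho I-H'(h)\,\bw\otimes\bw .
\end{equation}
At $\psi=0$, $\omega=\mu$, the matrix $\ba$ is given in the frame $(\be_r,\be_\theta)$ by
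\[
\ba_\mu=\operatorname{diag}(1,-q),\qquad q=\mu^2r^2-1.
\]
Thus the gas at rest, seen from the rotating frame, is a radially symmetric transonic flow with purely angular velocity.

Our starting point is the observation of Weng, Xin and Yuan \cite{WXY1} on the spiral flows of Courant and Friedrichs \cite{CF}. When the angular velocity is nonzero, the type of the equation is decided by the total Mach number, while the radial equations are singular only where the radial Mach number is one. The sonic circle is then noncharacteristic, and it is nonexceptional in the sense of Bers \cite{Bers}, that is, nowhere orthogonal to the velocity. Here this has two consequences. Radial derivatives can be recovered from angular ones across the sonic curve. Moreover, the characteristics reach that curve and return to the wall, and so define a circle map. The stability theory of \cite{WXY2} does not apply, because its conditions on the flow angle exclude a solid wall in a circulatory flow. Instead we straighten the characteristics, which requires a Diophantine rotation number.

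Besides the change of type, the main difficulty is that a disk filled with a uniform gas has no parameter to adjust. The linear spectrum is fixed, its arithmetic properties are unknown, and we cannot even exclude exact resonances between harmonics. We therefore use the amplitude itself. An explicit solution of the second order equation shows that, for large $k$, the rotation number and every resonant eigenvalue move at order exactly $\eps^2$. This opens a spectral gap of size $\eps^2$ for suitable $\eps$.

Several tools are borrowed from the theory of small divisors. These are the use of a parameter to fix a frequency \cite{Mos}, approximate inverses \cite{Zeh}, the separation of singular sites \cite{CW}, and badly approximable frequencies \cite{Bam}. Straightening diffeomorphisms and approximate solutions of high order were used for water waves in \cite{IP}.

In Section \ref{sec2} we construct approximate waves and compute the two frequency shifts. In Section \ref{sec3} we state the main theorem, select the amplitudes, and correct the approximate waves to exact ones.

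\section{Approximate spinning waves and their rotation number}\label{sec2}

Fix an integer $m\geq1$ and put
\[
g=\gamma+1,\qquad s=\log r,\qquad f_n(r)=J_n(nr),\qquad \psi_1=m^{-1}f_m(r)\sin m\theta .
\]
Then $f_m'(R)=0$, and $R\to\infty$ as $k\to\infty$. We always assume $|\mu-1|\leq\delta:=R^{-2}$. Functions are $2\pi/m$-periodic in $\theta$ unless stated otherwise, and potentials are odd in $\theta$. Matrix entries refer to the frame $(\be_r,\be_\theta)$. We write $\int$ for $\int_Ddx$, $\oint$ for $\int_{r=R}d\theta$, and $\|\cdot\|_l$ for the $C^l$ norm. Let $\cP_j$ be the set of sums of terms $a(r)\cos im\theta$, $a(r)\sin im\theta$ with $0\leq i\leq j$ and $j-i$ even.

Let $K=\{1/2\leq r\leq R\}$ and $K_\mu=\{1/\mu\leq r\leq R\}$. Let $E$ and $E_\mu$ be Seeley extension operators \cite{See} from these annuli to $\overline D$. They act in $r$ only, produce functions vanishing for $r\leq1/4$, and are bounded on each $C^l$ uniformly in $\mu$.

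Consider a small smooth pair $Z=(P,Q)$ on $K$ with $P$ even in $\theta$, $Q$ odd in $\theta$, and $P=0$ on $r=R$. It defines a diffeomorphism of $\overline D$ by $\chi(s,\theta)=(s+EP,\theta+EQ)$. The pullback of $\ba$ is
\[
\bb=(\det D\chi)\,(D\chi)^{-1}(\ba\circ\chi)(D\chi)^{-T},
\]
so that $\int\bb\nabla(v\circ\chi)\cdot\nabla(z\circ\chi)=\int\ba\nabla v\cdot\nabla z$. Since $(s,\theta)$ are conformal coordinates, the entries of $\bb$ can be computed with $D\chi$ taken in $(s,\theta)$. For $U=(\psi,\omega,Z)$ define
\begin{equation}\label{F}
F(U;\mu)=(F_1,F_2,F_3)=\Big(\dv(\rho\bw),\ \rho\bw\cdot\be_r|_{\p D},\ \Big(\frac{\bb}{b_{11}}-\ba_\mu\Big)\Big|_K\Big).
\end{equation}
We identify $F_3$ with the pair formed by its entries $12$ and $22$, which are odd and even in $\theta$ respectively. If $F_3=0$ on $K_\mu$, then $\chi$ maps the characteristics of $\ba_\mu$ to those of $\ba$. Hence $\mu$ labels the rotation number.

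\medskip
{\bf Problem I.} Given $N\geq3$, find polynomials $U_\eps=(\psi_\eps,\omega_\eps,Z_\eps)$ and $\mu_\eps$ in $\eps$,
\[
\psi_\eps=\sum_{j=1}^N\eps^j\psi_j,\quad Z_\eps=\sum_{j=1}^N\eps^jZ_j,\quad \omega_\eps=1+\omega_2\eps^2+\cdots,\quad \mu_\eps=1+\mu_2\eps^2+\cdots,
\]
with smooth $\psi_j,Z_j\in\cP_j$ and with $\omega_\eps,\mu_\eps$ even in $\eps$, such that $F(U_\eps;\mu_\eps)=O(\eps^{N+1})$ in every $C^l$.

\begin{theorem}\label{approx}
If $k\geq k_0(\gamma,m,N)$, then Problem I has a solution, and
\begin{equation}\label{twist}
\omega_2=\frac{g^2}{8\pi}+O\Big(\frac{\log R}R\Big)>0,\qquad \mu_2=-\frac{g^2}{8\pi}+O\Big(\frac{\log R}R\Big)<0 .
\end{equation}
\end{theorem}

\begin{remark}
{\it The constants in $\lesssim$, and in remainders expressed through $R$, depend only on $\gamma,m,N$. The constants $C,C_l$ and those in $O(\eps^j)$ may also depend on $R$. They do not depend on $\eps$, $\mu$ or the order $n$, except in expansions made for one fixed $n$.}
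\end{remark}

\subsection{The linear problem at the rest state}

Put $\alpha(r)=\sqrt{r^2-1}-\arccos(1/r)$, so that $\p_s\alpha=\sqrt{r^2-1}$. We need the following form of the classical asymptotics of Bessel functions.

\begin{lemma}\label{bessel}
For real $n\geq1$ and $r\geq2$,
\[
f_n=A_n(r^2-1)^{-1/4}\cos\Theta_n,\qquad \p_sf_n=-nA_n(r^2-1)^{1/4}\sin\Theta_n,
\]
where $0<\p_r\Theta_n\leq2n$ and, with absolute constants,
\begin{equation}\label{phase}
A_n^2=\frac2{\pi n}\Big(1+O\Big(\frac1{nr}\Big)\Big),\qquad
\Theta_n=n\alpha-\frac\pi4+\frac{1+2\cos2\Theta_n}{8nr}+O\Big(\frac1{nr^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $a=n\sqrt{r^2-1}$ and $b=r^2/(2r^2-2)\leq2/3$. The equation $\p_s^2f_n+a^2f_n=0$ becomes
\[
\p_s\Theta_n=a-b\sin2\Theta_n,\qquad \p_s\log A_n=b\cos2\Theta_n .
\]
By Hankel's formula \cite[\S7.21]{Wat}, $A_n^2\to2/(\pi n)$ and $\Theta_n-n\alpha\to-\pi/4$ as $r\to\infty$, for a suitable branch of $\Theta_n$. Insert $1=(\p_s\Theta_n+b\sin2\Theta_n)/a$ and integrate by parts:
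\[
\int_s^\infty b\sin2\Theta_n\,ds=\frac{b\cos2\Theta_n}{2a}+\int_s^\infty\Big(\frac{b^2}{2a}+\p_s\Big(\frac b{2a}\Big)\cos2\Theta_n-\frac{b^2}{2a}\cos4\Theta_n\Big)ds .
\]
The same device shows that the two oscillatory terms in the last integral contribute $O(a^{-2})$. Since $b=\frac12+O(r^{-2})$, this gives the formula for $\Theta_n$. One such integration by parts gives the formula for $A_n$.
\end{proof}

Since $\Theta_m(R)\in\pi\mathbb Z$, it follows that
\begin{equation}\label{quarter}
m\alpha(R)\equiv\frac\pi4-\frac3{8mR}+O(R^{-2})\pmod\pi .
\end{equation}
Let $\Lambda_\mu=-\dv(\ba_\mu\nabla\,\cdot)=-\Delta+\mu^2\p_\theta^2$, with the Neumann condition. It has an orthogonal basis of eigenfunctions
\[
f_n(\zeta r)\sin n\theta,\qquad n\in m\mathbb N,\quad \zeta>0,\quad f_n'(\zeta R)=0,
\]
with eigenvalues $\lambda=n^2(\zeta^2-\mu^2)$. We call the pair $(n,\zeta)$ \emph{singular} if $|\lambda|\leq\delta$.

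To compute $\mu_2$ we also use harmonics $a(r)\sin n\theta$ of real order $n\geq m$. For these, $\theta$ runs over $\mathbb R$, and an integral in $\theta$ means $2\pi$ times the mean value. Different harmonics are still orthogonal, and integration by parts and the change of variables $\chi$ remain valid.

\begin{lemma}\label{sep}
For large $k$ the following hold.
\begin{enumerate}
\item[(1)] $f_{jm}'(R)\neq0$ for $2\leq j\leq N$, and $\sin(jm\alpha(R))\neq0$ for $1\leq j\leq N$.
\item[(2)] If $(n,\zeta)\neq(n',\zeta')$ are singular pairs of real orders $n,n'\geq m$, then $|n-n'|\notin\{0,m,2m\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $f'_{jm}(R)=0$, then \eqref{phase} and \eqref{quarter} give
\[
\frac{(j-1)\pi}4-\frac3{8mR}\Big(j-\frac1j\Big)+O(R^{-2})\in\pi\mathbb Z .
\]
This is impossible for $2\leq j\leq N$ and large $R$. The second claim follows from \eqref{quarter} in the same way.

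(2) Suppose $n'=n+jm$ with $j\in\{0,1,2\}$. Both $\zeta$ and $\zeta'$ are within $2\delta/n^2$ of $\mu$, and $n'\leq 3n$. By Lemma \ref{bessel},
\[
\Theta_{n'}(\zeta'R)-\Theta_n(\zeta R)=jm\alpha(R)+O(R^{-1}).
\]
The left side belongs to $\pi\mathbb Z$. By \eqref{quarter}, $j=0$ and the left side vanishes. Then $\zeta=\zeta'$, because $\Theta_n$ is increasing.
\end{proof}

Let $Y$ be the Hilbert space with norm $\|v\|_Y=\|(1+|\Lambda_\mu|)^{1/2}v\|_{L^2}$, and let $Y'$ be its dual. Put $\eta=\max(\mu^{-1}-r,0)$.

\begin{lemma}\label{trace}
One has $\int\eta^3|\nabla v|^2+\oint v^2\leq C\|v\|_Y^2$. This also holds for harmonics of real order $n\geq m$.
\end{lemma}

\begin{proof}
By orthogonality it suffices to treat one harmonic $n$. An eigenfunction satisfies $\int|\nabla v|^2=(\lambda+\mu^2n^2)\int v^2$. So on the spectral subspace $\lambda>n^2$ the $Y$ norm controls the $H^1$ norm, and the claim follows.

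On the subspace $\lambda\leq n^2$ we have $|\lambda|\leq Cn^2$. Hence
\begin{equation}\label{low}
\|\Lambda_\mu v\|_{L^2}+\|\nabla v\|_{L^2}\leq Cn\|v\|_Y .
\end{equation}
Multiplication of $\Lambda_\mu v$ by $\eta^2v$ gives
\[
\int\eta^2\Big(\frac12v_r^2+(1-\mu^2r^2)\frac{v_\theta^2}{r^2}\Big)\leq2\int v^2+Cn\|v\|_Y\|\eta^2v\|_{L^2}.
\]
The left side controls $\int\eta^3|\nabla v|^2$, and $n\|\eta^2v\|_{L^2}\leq C\|\eta^{3/2}\nabla v\|_{L^2}$. This proves the interior bound. Next, $r^2\Lambda_\mu=-\p_s^2+q\p_\theta^2$ yields the Rellich identity
\begin{equation}\label{rellich}
\int_{r=r_1}(v_s^2+qv_\theta^2)\,d\theta=2\int_{r<r_1}\big(\mu^2v_\theta^2-v_s\Lambda_\mu v\big)\,dx .
\end{equation}
Take $r_1=R$, where $q>0$. By \eqref{low}, $n^2\oint v^2\leq Cn^2\|v\|_Y^2$.
\end{proof}

\subsection{Straightening of the characteristics}

Let $\xi=(P,Q)$ be a vector field in $(s,\theta)$, with the same symmetries and boundary condition as $Z$. If $\chi$ is varied in the direction $(D\chi)\xi$, the variation of $\bb$ is
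\[
\xi\cdot\nabla\bb+(\dv\xi)\bb-(D\xi)\bb-\bb(D\xi)^T,
\]
with all operations taken in $(s,\theta)$. Since $\bb=b_{11}(\ba_\mu+F_3)$, we obtain, on $K$ or on $K_\mu$,
\begin{equation}\label{killing}
\begin{gathered}
\big\|\p_ZF_3[(D\chi)\xi]-\cK\xi\big\|_0\leq C\|F_3\|_1\|\xi\|_1,\\
\cK\xi:=\big(qP_\theta-Q_s,\ 2q(Q_\theta-P_s)-q_sP\big).
\end{gathered}
\end{equation}
For a pair $X=(X^1,X^2)$ with $X^1$ odd and $X^2$ even in $\theta$, set $\ell(X)=\int_{K_\mu}q^{-1/2}X^2\,ds\,d\theta$.

\begin{lemma}\label{Kinv}
One has $\ell(\cK\xi)=0$. Conversely, let $\ell(X)=0$.
\begin{enumerate}
\item[(1)] If $\mu=1$ and $X\in\cP_j$ is smooth on $K$, $j\leq N$, then $\cK\xi=X$ has a smooth solution $\xi\in\cP_j$ on $K$.
\item[(2)] Let $X$ be smooth on $K_\mu$, and let $|\sin(n\alpha(\mu R))|\geq\tau/n$ for some $\tau>0$ and all $n\in\mathbb N$. Then $\cK\xi=X$ has a solution on $K_\mu$, linear in $X$, with $\|\xi\|_l\leq C_l\tau^{-1}\|X\|_{l+4}$ for all $l$.
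\end{enumerate}
In both cases $P=0$ on $r=R$.
\end{lemma}

\begin{proof}
The first claim follows from $2qP_s+q_sP=2\sqrt q\,(\sqrt qP)_s$. For the Fourier coefficients of order $n$, the equation $\cK\xi=X$ reads
\begin{equation}\label{ode}
Q_s=-nqP-X^1,\qquad 2qP_s+q_sP=2nqQ-X^2 .
\end{equation}
Let $s_*=-\log\mu$, write $q=(s-s_*)\tilde q$ with $\tilde q>0$ smooth, and put $s_t=s_*+t(s-s_*)$. The bounded solution of the second equation is $P=\mathcal I(nqQ-\frac12X^2)$, where
\[
\mathcal If(s)=\int_0^1\frac{f(s_t)\,dt}{\sqrt{t\,\tilde q(s)\tilde q(s_t)}} .
\]
Both $f\mapsto\mathcal If$ and $f\mapsto q^{-1}\mathcal I(qf)$ are bounded on every $C^l$. Since $\p_s\mathcal I(qf)=f-\frac12q_sq^{-1}\mathcal I(qf)$, the map $f\mapsto\mathcal I(qf)$ gains one derivative.

The first equation is now a Volterra equation for $Q$. For each value of $Q(s_*)$ it has a unique solution, smooth across $s_*$. For $s>s_*$,
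\begin{equation}\label{rot}
\p_s\big(e^{-in\alpha(\mu r)}(Q+i\sqrt qP)\big)=-e^{-in\alpha(\mu r)}\Big(X^1+\frac{iX^2}{2\sqrt q}\Big).
\end{equation}
So if $\sin(n\alpha(\mu R))\neq0$, exactly one value of $Q(s_*)$ gives $P=0$ at $r=R$. For $n=0$ we have $Q=0$ and $P=-\frac12\mathcal IX^2$, which vanishes at $r=R$ because $\ell(X)=0$. With Lemma \ref{sep}(1), this proves (1).

In case (2), denote the coefficients of order $n\geq1$ by $\xi_n$ and $X_n$. Formula \eqref{rot} bounds $Q$ by $C\tau^{-1}n\|X_n\|_0$. The properties of $\mathcal I$ and \eqref{ode} then give
\[
\|\xi_n\|_0\leq C\tau^{-1}n^2\|X_n\|_0,\qquad \|\xi_n\|_l\leq C_l(n\|\xi_n\|_{l-1}+\|X_n\|_l).
\]
Hence $n^j\|\xi_n\|_l\leq C_{l+j}\tau^{-1}n^{-2}\|X\|_{l+j+4}$, and we sum over $n$.
\end{proof}

The first part of Theorem \ref{approx} follows by induction on $j$. Derivatives preserve $\cP_j$, and $\cP_i\cP_j\subset\cP_{i+j}$. Put $\Box=\Delta-\p_\theta^2$. At order $\eps^j$, $j\geq2$, the equations $F_1=F_2=0$ take the form
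\[
\Box\psi_j-2\omega_{j-1}\p_\theta^2\psi_1=\text{a known odd element of }\cP_j,\qquad \p_r\psi_j|_{\p D}=0 .
\]
On the harmonic $n$ this is a Neumann problem for $\Delta+n^2$. By Lemma \ref{sep}(1) its only solvability condition is orthogonality to $\psi_1$, which determines $\omega_{j-1}$. For even $j$ the harmonic $m$ is absent, so $\omega_{j-1}=0$.

Once $\psi_\eps,\omega_\eps$ are known, the equation $F_3=0$ at order $\eps^j$, $j\geq1$, is
\[
\cK Z_j+(0,2\mu_jr^2)=\text{a known element of }\cP_j,
\]
with $\cK$ taken at $\mu=1$. Since $\ell(0,r^2)>0$, we can choose $\mu_j$ so that Lemma \ref{Kinv}(1) applies, and $\mu_j=0$ for odd $j$. This solves Problem I.

We next express the linearized operator in the straightened coordinates. For $U$ near $(0,1,0)$ set
\[
\sigma^2=1+E(b_{11}-1),\qquad \tilde\bb=\bb-\sigma^2E_\mu F_3,\qquad \bc=\sigma^{-2}\tilde\bb-\ba_\mu .
\]
The matrix $\bc$ is smooth and vanishes on $K_\mu$, so $|\bc|\leq C\|\bc\|_3\eta^3$. An integration by parts gives
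\begin{equation}\label{normal}
\begin{gathered}
\int\tilde\bb\nabla\frac z\sigma\cdot\nabla\frac{z'}\sigma=\langle(\Lambda_\mu+B)z,z'\rangle,\\
\langle Bz,z'\rangle=\int(\bc\nabla z\cdot\nabla z'+Vzz')-\oint\beta zz',
\end{gathered}
\end{equation}
where $V=\sigma^{-1}\dv((\ba_\mu+\bc)\nabla\sigma)$ and $\beta=\sigma_s/\sigma$. By Lemma \ref{trace},
\begin{equation}\label{Bbound}
\|B\|_{Y\to Y'}\leq C(\|\bc\|_3+\|V\|_0+\|\beta\|_0).
\end{equation}
Take $U=U_\eps$ and $\mu=\mu_\eps$. The coefficients of $\eps^j$, $j=1,2$, in $\bc,V,\beta$ lie in $\cP_j$, and those of $\bc$ vanish on $K$. Therefore
\begin{equation}\label{Bexp}
B=\eps B_1+\eps^2B_2+O(\eps^3)\quad\text{as an operator }Y\to Y'.
\end{equation}
Here $B_1$ maps the harmonic $n$ into the harmonics $n\pm m$, and $B_2$ maps it into $n$ and $n\pm2m$.

Let $(n,\zeta)$ be singular, with $n\in m\mathbb N$ or $n\geq3m$, and let $v$ be its eigenfunction normalized in $L^2$. By Lemma \ref{sep}(2), $\Lambda_\mu^{-1}:Y'\to Y$ has norm at most $1+\delta^{-1}$ on the harmonics $n\pm m$. Hence
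\begin{equation}\label{cn}
c_n(\mu):=\langle(B_2-B_1\Lambda_\mu^{-1}B_1)v,v\rangle\quad\text{satisfies}\quad|c_n(\mu)|\leq C_*,
\end{equation}
with $C_*$ independent of $n$ and $\mu$.

\subsection{Proof of Theorem \ref{approx}}

It remains to prove \eqref{twist}. Put $\cN(v,z)=\nabla v\cdot\nabla z-v_\theta z_\theta$. Since $H'(0)=1$ and $H''(0)=3-g$, Taylor expansion gives
\begin{align}
\int\rho\bw\cdot\nabla z&=\int(\nabla\psi\cdot\nabla z-\omega^2\psi_\theta z_\theta)+\tfrac12T(\psi,\psi,z)+\tfrac16T_4(\psi,\psi,\psi,z)+\cdots,\label{exp1}\\
\int\ba\nabla v\cdot\nabla z&=\int(\nabla v\cdot\nabla z-\omega^2v_\theta z_\theta)+T(\psi,v,z)+\tfrac12T_4(\psi,\psi,v,z)+\cdots.\label{exp2}
\end{align}
At $(\psi_\eps,\omega_\eps)$ the omitted terms are $O(\eps^4)$ and $O(\eps^3)$ respectively. Here
\[
T(\psi,v,z)=\int\big(\psi_\theta\cN(v,z)+v_\theta\cN(\psi,z)+z_\theta\cN(\psi,v)+g\psi_\theta v_\theta z_\theta\big),
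\]
and $T_4$ is the integral of a four-linear expression, with constant coefficients, in the gradients and the $\theta$-derivatives of its arguments.

Call a real number $n$ \emph{resonant} if $f_n'(R)=0$ and either $n=m$ or $n\geq3m$. The next lemma is the central computation.

\begin{lemma}\label{inter}
Let $n$ be resonant and let $v$ be a multiple of $f_n\sin n\theta$. There is a function $y=y[v]$, linear in $v$ and containing only the harmonics $n\pm m$, such that
\begin{equation}\label{corr}
\int\cN(y,z)+T(\psi_1,v,z)=0\quad\text{for all }z .
\end{equation}
Uniformly in $n$,
\[
\frac{T(\psi_1,v,y)}{\int v_\theta^2}=\frac{g^2}{2\pi}+O\Big(\frac{\log R}R\Big),\qquad \frac{T_4(\psi_1,\psi_1,v,v)}{\int v_\theta^2}=O\Big(\frac{\log R}R\Big).
\]
\end{lemma}

\begin{proof}
Write $u=\psi_1$, $v=f_n\sin n\theta$, $q=r^2-1$ and $G=(u_\theta v_\theta)_\theta$.

{\it Step 1. The corrector.} The functions $u,v$ solve $\Box u=\Box v=0$ with the Neumann condition. Thus $\Box(uv)=2\cN(u,v)$, and integration by parts gives
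\[
T(u,v,z)=-\int\big(\Box(uv)_\theta+gG\big)z .
\]
So \eqref{corr} is the Neumann problem $-\Box y=\Box(uv)_\theta+gG$. Since $r^2\Box=\p_s^2-q\p_\theta^2$ and $q_s=2r^2$, direct differentiation shows that
\[
y_1=\tfrac12(u_\theta v_s+v_\theta u_s)\quad\text{satisfies}\quad\Box y_1=G .
\]
On $r=R$ we have $y_1=0$ and
\[
\p_sy_1=\frac12qG=-\frac{qn}4f_mf_n\sum_\pm(n\pm m)\sin(n\pm m)\theta .
\]
When $n=m$, the term with $n-m$ is omitted here and below. By \eqref{phase} and \eqref{quarter}, $\Theta_{n\pm m}(R)\equiv\pm\pi/4+O(R^{-1})$ modulo $\pi$. Hence a combination $y_2$ of the functions $f_{n\pm m}\sin(n\pm m)\theta$ has $\p_sy_2=\p_sy_1$ on $r=R$. Then
\[
y=-(uv)_\theta+g(y_2-y_1)
\]
solves \eqref{corr}. Both $(uv)_\theta$ and $y_2-y_1$ satisfy the Neumann condition, so Green's formula yields
\begin{equation}\label{three}
T(u,v,y)=\int y\,\Box y=2\int(uv)_\theta\big(\cN(u,v)_\theta+gG\big)+g^2\int y_1G-g^2\oint y_2\p_sy_2 .
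\end{equation}

{\it Step 2. The interior terms.} By \eqref{rellich} and Lemma \ref{bessel},
\begin{equation}\label{lommel}
\int v_\theta^2=\frac{q(R)}2\oint v_\theta^2=\frac\pi2q(R)n^2f_n(R)^2=nR\,(1+O(R^{-1})).
\end{equation}
On a circle of radius $r\geq2$, the $\theta$-integral of $v_\theta^2+|\nabla v|^2$ is $\lesssim n/r$. The integral of the same quantity over $\{r<2\}$ is $\lesssim n$. This follows from \eqref{rellich} with $r_1=2$ and from $\int_{r<2}\cN(v,v)\,dx=\int_{r=2}vv_s\,d\theta$. Consequently
\[
I:=\int\frac{v_\theta^2+|\nabla v|^2}{1+r}\lesssim n\log R\lesssim\frac{\log R}R\int v_\theta^2 .
\]
Also $|\p_\theta^ju|+|\nabla\p_\theta^ju|\lesssim(1+r)^{-1/2}$ for $j\leq2$. This gives the bound for $T_4$.

Expand the first integral on the right of \eqref{three}. On each circle, $\p_\theta$ multiplies the $L^2$ norms of $v$ and of its derivatives by $n$. So every term with at most two derivatives in total on the two factors $v$ is $\lesssim I$. The two remaining terms are
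\[
\int uv_\theta\cN(u,v_\theta)=\frac14\int\cN(u^2,v_\theta^2)=-\frac12\int\cN(u,u)v_\theta^2,\qquad \int uu_\theta v_\theta v_{\theta\theta}=-\frac12\int(uu_\theta)_\theta v_\theta^2 ,
\]
and they are also $\lesssim I$.

For the second integral, integration by parts in $\theta$ gives
\[
\int y_1G=-\frac14\int\p_s(u_\theta^2v_\theta^2)-\frac12\int(u_\theta u_{\theta\theta}v_sv_\theta+v_\theta v_{\theta\theta}u_su_\theta).
\]
If $n\neq m$, the last integral vanishes because $\sin2m\theta$ and $\sin2n\theta$ are orthogonal. If $n=m$, then $v=mu$ and one finds $\int y_1G=-\frac16\int\p_s(u_\theta^2v_\theta^2)$. In both cases we use $\int\p_sf=R^2\oint f-2\int f$ and \eqref{lommel} to get
\[
\Big|\int y_1G\Big|\lesssim R\oint v_\theta^2+I\lesssim\frac{\log R}R\int v_\theta^2 .
\]

{\it Step 3. The boundary term.} At $r=R$ we have $f_j/\p_sf_j=-\cot\Theta_j/(j\sqrt q)$. Hence
\[
-\oint y_2\p_sy_2=\frac\pi{16}q^{3/2}n^2f_m^2f_n^2\sum_\pm(n\pm m)\cot\Theta_{n\pm m}.
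\]
By \eqref{phase}, $\Theta_{n\pm m}\equiv\pm m\alpha(R)+O(1/(nR))$ modulo $\pi$. The sum therefore equals $2m\cot(m\alpha(R))+O(R^{-1})=2m+O(R^{-1})$, uniformly in $n$. Moreover $\sqrt qf_m^2=2/(\pi m)+O(R^{-1})$ at $r=R$. Division by \eqref{lommel} gives $1/(2\pi)+O(R^{-1})$, and the lemma follows.
\end{proof}

By \eqref{exp1}, $\psi_2=\frac12y[\psi_1]$. The coefficient of $\eps^3$ in \eqref{exp1}, with $z=\psi_1$, gives
\[
2\omega_2\int(\p_\theta\psi_1)^2=T(\psi_1,\psi_1,\psi_2)+\tfrac16T_4(\psi_1,\psi_1,\psi_1,\psi_1).
\]
Lemma \ref{inter} now yields the formula for $\omega_2$ in \eqref{twist}.

Fix a resonant $n$, normalize $\int v^2=1$, and put $v_\eps=v+\eps y[v]$. At $(\psi_\eps,\omega_\eps)$, \eqref{exp2} and \eqref{corr} imply
\begin{equation}\label{quasi}
\int\ba\nabla v_\eps\cdot\nabla z=O(\eps^2)\|z\|_{H^1},\qquad \int\ba\nabla v_\eps\cdot\nabla v_\eps=\eps^2n^2\nu_n+O(\eps^3),
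\end{equation}
where
\[
n^2\nu_n=-2\omega_2n^2+T(\psi_1,v,y[v])+T(\psi_2,v,v)+\tfrac12T_4(\psi_1,\psi_1,v,v).
\]
The term $T(\psi_2,v,v)$ vanishes by orthogonality if $n\neq m$, and it equals $\frac12T(\psi_1,v,y[v])$ if $n=m$. Thus, uniformly in $n$,
\begin{equation}\label{nu}
\nu_m=\frac{g^2}{2\pi}+O\Big(\frac{\log R}R\Big),\qquad \nu_n=\frac{g^2}{4\pi}+O\Big(\frac{\log R}R\Big)\quad(n\geq3m).
\end{equation}

We compute $\nu_n$ a second time in the straightened coordinates, with $U=U_\eps$ and $\mu=\mu_\eps$. Write $\sigma\cdot(v_\eps\circ\chi)=v+\eps z_1+\eps^2z_2+\cdots$. The function $z_1$ contains only the harmonics $n\pm m$. Since $\tilde\bb=\bb+O(\eps^3)$, the first relation in \eqref{quasi}, together with \eqref{normal} and \eqref{Bexp}, gives $\Lambda_1z_1+B_1v=0$. Since $\Lambda_1v=0$, the second relation then gives
\begin{equation}\label{match}
n^2\nu_n=-2\mu_2n^2+c_n(1).
\end{equation}
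By Lemma \ref{bessel}, the continuous function $n\mapsto f_n'(R)$ changes sign infinitely often as $n\to\infty$. So there are arbitrarily large resonant real numbers $n$. Let $n\to\infty$ along them, with $R$ fixed. Then \eqref{cn} and \eqref{match} show that $\nu_n\to-2\mu_2$, and \eqref{nu} gives the formula for $\mu_2$. Theorem \ref{approx} is proved. \qed

\medskip
We enlarge $k_0$ so that $\nu_n\geq g^2/(8\pi)$ for every resonant $n$.

\section{Shock-free spinning waves in a disk}\label{sec3}

We now pass from approximate waves to exact ones. In the original variables the problem is the following.

\medskip
{\bf Problem II.} Find a constant $\Omega>0$ and a nonradial function $\Phi\in C^\infty(\overline{\mathbb D})$ such that $\bu=\nabla\varphi$, $\varphi=\Phi(r,\theta-\Omega t)$, and $\rho=H(-\p_t\varphi-\frac12|\nabla\varphi|^2)>0$ solve \eqref{euler}.

\begin{theorem}\label{main}
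Let $\gamma>1$ and let $m\geq1$ be an integer. There is $k_0=k_0(\gamma,m)$ with the following property. Let $\kappa$ be the $k$-th positive zero of $J_m'$, with $k\geq k_0$. Then there is a set $\cE\subset(0,1)$ such that $\cE\cap[\eps_1,2\eps_1]$ is uncountable for every small $\eps_1>0$, and for each $\eps\in\cE$ Problem II has a solution with the following properties.
\begin{enumerate}
\item[(A)] With remainders in $C^2(\overline{\mathbb D})$, uniformly in $t$,
\[
\Phi=\frac\eps\kappa J_m(\kappa r)\sin m\theta+O(\eps^2),\qquad \rho=1+\eps J_m(\kappa r)\cos m(\theta-\Omega t)+O(\eps^2).
\]
\item[(B)] The frequency is $m\Omega=\kappa(1+\omega_2\eps^2+O(\eps^4))$, where $\omega_2>0$ and $\omega_2\to(\gamma+1)^2/(8\pi)$ as $k\to\infty$.
\item[(C)] The relative velocity $\bu-\Omega r\be_\theta$ is subsonic inside and supersonic outside a smooth closed curve $r=m/\kappa+O(\eps)$. All sonic points are nonexceptional.
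\end{enumerate}
\end{theorem}

\begin{remark}
{\it These solutions are periodic in time, and they contain compressions which never break. They also solve the three-dimensional Euler system in a circular cylinder, with constant entropy and zero axial velocity, which is the setting of \cite{MM}.}
\end{remark}

\begin{remark}
{\it The pressure law enters only through the smoothness of $H$ and the condition $g=3-H''(0)\neq0$. So the theorem holds for every smooth $p(\rho)$ with $p'(1)=1$ which is genuinely nonlinear at $\rho=1$, with $2+p''(1)$ in place of $\gamma+1$.}
\end{remark}

\begin{remark}
{\it The finitely many modes with $k<k_0$ are not covered, and neither are standing waves. We do not claim that $\cE$ has positive measure.}
\end{remark}

The parameters are chosen in the following order. The integer $N$ is an absolute constant, specified in Section \ref{iteration}. Then $k\geq k_0(\gamma,m,N)$ is fixed, and finally $\eps$ is taken small. From now on $\mu=\mu_\eps$, and $F(U)$ denotes $F(U;\mu_\eps)$ \emph{with $F_3$ restricted to $K_\mu$}. We put $\|U\|_l=\|\psi\|_l+|\omega|+\|Z\|_l$.

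\subsection{Selection of the amplitudes}

For $n\in\mathbb N$ let
\[
\Sigma_n=\tfrac1{4n}\mathbb Z\ \cup\ \{\alpha(r)/\pi:\ r\geq2,\ f_n'(r)=0\}.
\]
By Lemma \ref{bessel}, each point of $\Sigma_n$ can be attached to an element of $\frac1{4n}\mathbb Z$ at distance at most $C/n^2$, with at most two points attached to each element. The next proof uses a weight of the kind employed in the potential game of \cite{FSU}.

\begin{lemma}\label{cantor}
For every $M\geq1$ there is an integer $n_0$ with the following property. Every closed interval $I_0$ of sufficiently small length $h_0$ contains uncountably many $x$ such that
\[
\operatorname{dist}(x,\Sigma_n)\geq Mh_0n^{-2}\quad\text{for all }n\geq n_0 .
\]
\end{lemma}

\begin{proof}
Let $\tau=Mh_0\leq1$. For $n\geq n_0$, call the open intervals of radius $\tau/n^2$ centered at the points of $\Sigma_n$ \emph{bad intervals of level $n$}. Put $h_i=2^{-10i}h_0$ and $N_i=h_i^{-1/2}$. For a closed interval $I$ of length $h_i$ set
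\[
w(I)=\sum(|I'|/h_i)^{2/3},
\]
where the sum runs over the bad intervals $I'$ of level at most $N_i$ that meet $I$. We construct nested intervals $I_i$ of length $h_i$ with $w(I_i)\leq2^{-10}$.

For $n\leq N_0$, at most $C$ bad intervals of level $n$ meet $I_0$. Hence $w(I_0)\leq CM^{2/3}\sum_{n\geq n_0}n^{-4/3}$, which is at most $2^{-10}$ for large $n_0$.

Given $I_i$, divide it into $2^{10}$ equal pieces. A bad interval counted in $w(I_i)$ is shorter than a piece, so it meets at most two pieces. The average contribution of these intervals to the weight of a piece is thus at most $2\cdot2^{-10}\cdot2^{20/3}w(I_i)\leq w(I_i)/5$. For at least half of the pieces this contribution is at most $2^{-11}$.

Next consider the bad intervals of level $N_i<n\leq32N_i$ which meet $I_i$. Their attached fractions lie within $Ch_i$ of $I_i$ and have denominators at most $128N_i$. So these fractions take at most $C$ distinct values. Fix such a value $x'$. The integers $n$ with $4nx'\in\mathbb Z$ are the multiples of some $n'$, and $x'$ is the center of a bad interval of level $n_0n'$. If $n_0n'$ were less than a small constant times $\sqrt\tau N_i$, that interval would contain $I_i$ and be counted in $w(I_i)$, which is impossible. Hence $x'$ occurs at no more than $32N_i/n'\leq Cn_0\tau^{-1/2}$ levels. Each new bad interval contributes at most $C\tau^{2/3}$ to the weight of a piece. Their total contribution is at most $Cn_0\tau^{1/6}$, which is at most $2^{-11}$ for small $h_0$.

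Thus there are two disjoint choices of $I_{i+1}$ at each step, and we obtain uncountably many limit points. None of them lies in a bad interval, since otherwise $w(I_i)\to\infty$.
\end{proof}

Since $\mu_2\neq0$, the map $\eps\mapsto x=\alpha(\mu_\eps R)/\pi$ sends $[\eps_1,2\eps_1]$ bijectively onto an interval of length comparable to $\eps_1^2$. For a singular pair, $|\zeta^2-\mu^2|$ is comparable to $|\alpha(\zeta R)/\pi-x|$. Also $\frac1n\mathbb Z\subset\Sigma_{n_0n}$ for every $n\geq1$. Applying Lemma \ref{cantor} with $M$ large, we arrive at the following statement.

\begin{proposition}\label{amp}
There are an integer $n_0$ and a set $\cE$, with $\cE\cap[\eps_1,2\eps_1]$ uncountable for all small $\eps_1$, such that for $\eps\in\cE$
\begin{align}
n^2|\zeta^2-\mu^2|&\geq(C_*+1)\eps^2&&\text{for all singular }(n,\zeta)\text{ with }n\in m\mathbb N,\ n\geq n_0,\label{gap}\\
|\sin(n\alpha(\mu R))|&\geq\eps^3/n&&\text{for all }n\in\mathbb N.\label{dioph}
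\end{align}
\end{proposition}

\subsection{The linearized problem of mixed type}

Let $\eps\in\cE$ be small, and let $U$ be smooth with
\begin{equation}\label{ball}
\|U-U_\eps\|_d\leq\eps^d .
\end{equation}
Here $d\geq20$ is an absolute integer, which will be increased finitely many times, and $N\geq d$. By \eqref{Bbound}, the expansion \eqref{Bexp} remains valid at $U$, with the same $B_1$ and $B_2$.

\begin{lemma}\label{basic}
The operator $\Lambda_\mu+B:Y\to Y'$ is invertible, and its inverse has norm at most $C\eps^{-2}$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection on the singular pairs, and let $\Pi^\perp=1-\Pi$. The block $\Pi^\perp(\Lambda_\mu+B)\Pi^\perp$ has a uniformly bounded inverse, by a Neumann series. On the range of $\Pi$ the norms of $Y$, $L^2$ and $Y'$ are equivalent. So it suffices to invert the Schur complement
\[
\Pi\big(\Lambda_\mu+\eps B_1+\eps^2(B_2-B_1\Lambda_\mu^{-1}\Pi^\perp B_1)\big)\Pi+O(\eps^3).
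\]
By Lemma \ref{sep}(2), $\Pi B_1\Pi=0$ and the term of order $\eps^2$ is diagonal. Up to an operator of norm $O(\eps^3)$, the Schur complement is therefore diagonal, with entries
\[
n^2(\zeta^2-\mu^2)+\eps^2c_n(\mu).
\]
There are three cases.

{\bf Case a}: $n\geq n_0$. By \eqref{cn} and \eqref{gap}, the entry has modulus at least $\eps^2$.

{\bf Case b}: $n<n_0$ and $\zeta\neq1$. These pairs belong to a fixed finite set, and their entries stay away from zero as $\eps\to0$.

{\bf Case c}: $n<n_0$ and $\zeta=1$. Then $n\neq2m$ by Lemma \ref{sep}(1), so $n$ is resonant. On the harmonics $n\pm m$ the operator $\Lambda_\mu-\Lambda_1$ is a scalar of size $O(\eps^2)$, so $c_n(\mu)\to c_n(1)$. By \eqref{match} the entry equals $\eps^2(n^2\nu_n+o(1))$, and $\nu_n\geq g^2/(8\pi)$.

All entries thus have modulus at least $\eps^2/C$, and the error $O(\eps^3)$ is absorbed.
\end{proof}

Put $\Gamma_l=1+\|\bc\|_l+\|V\|_l+\|\beta\|_l$. We use the standard tame estimates in $C^l$ for products, compositions and inverses of diffeomorphisms; see \cite[Part II]{Ham}. They give $\Gamma_l\leq C_l\|U\|_{l+3}$.

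\begin{lemma}\label{reg}
For smooth odd data $X=(X_1,X_2)$, the problem
\[
\dv((\ba_\mu+\bc)\nabla z)-Vz=X_1\ \text{ in }D,\qquad z_s-\beta z=X_2\ \text{ on }\p D
\]
has a unique smooth odd solution, and
\[
\|z\|_l\leq C_l\eps^{-2l-6}\big(\|X\|_{l+2}+\Gamma_{l+7}\|X\|_2\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{trace} the data define an element of $Y'$. Lemma \ref{basic} gives a unique weak solution $z\in Y$.

We first estimate the angular derivatives. The $j$-th $\theta$-derivatives of the entries of $\bc$ are bounded by $C_j\Gamma_{j+3}\eta^3$. By Lemma \ref{trace}, the block of $B$ between the harmonics $n'$ and $n$ therefore has norm at most $C_j\Gamma_{j+3}(1+|n-n'|)^{-j}$ from $Y$ to $Y'$. Let $\mathcal M$ multiply the harmonic $n$ by $\min(n,M)$. We have
\[
|\min(n,M)^l-\min(n',M)^l|\leq C_l\big(|n-n'|\min(n',M)^{l-1}+|n-n'|^l\big).
\]
Young's convolution inequality, with $j=3$ and $j=l+2$, then gives
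\[
\|[\mathcal M^l,B]z\|_{Y'}\leq C_l\big(\Gamma_6\|\mathcal M^{l-1}z\|_Y+\Gamma_{l+5}\|z\|_Y\big),
\]
uniformly in $M$. Here $\Gamma_6\leq C$, and $\mathcal M$ commutes with $\Lambda_\mu$. Apply Lemma \ref{basic} to $\mathcal M^lz$, use induction on $l$, and let $M\to\infty$. Since $\|\nabla v\|_{L^2}\leq Cn\|v\|_Y$ on the harmonic $n$, we obtain for $l\geq1$
\begin{equation}\label{tang}
\|\p_\theta^{l-1}z\|_{H^1}\leq C\big\||\p_\theta|^lz\big\|_Y\leq C_l\eps^{-2l-2}\big(\|X\|_l+\Gamma_{l+5}\|X\|_0\big).
\end{equation}

In $\{r<3/4\}$ the equation is uniformly elliptic, and interior estimates apply. In $\{r\geq1/4\}$ the coefficient of $z_{rr}$ is $1+O(\eps)$, including on the sonic circle. There the equation expresses $z_{rr}$ through $X_1$, $z$, $\nabla z$ and $\nabla z_\theta$. Differentiate this relation, and use induction on the number of radial derivatives together with the product estimates. For $l\geq2$ this gives
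\[
\|z\|_{H^l}\leq C_l\big(\|\p_\theta^{l-1}z\|_{H^1}+\|z\|_{H^{l-1}}+\|X\|_{l-2}+\Gamma_l(\|z\|_{H^1}+\|X\|_0)\big).
\]
The lemma follows from \eqref{tang} and the embedding $H^{l+2}\subset C^l$.
\end{proof}

Lemmas \ref{Kinv} and \ref{reg} combine into an approximate inverse for the whole system.

\begin{proposition}\label{inverse}
There is an absolute integer $d$ such that, if $N\geq d$, $\eps\in\cE$ is small and \eqref{ball} holds, there is a linear operator $\Xi(U)$ satisfying
\begin{align}
\|\Xi(U)X\|_l&\leq C_l\eps^{-d(l+1)}\big(\|X\|_{l+d}+\|U\|_{l+d}\|X\|_d\big),\qquad l\geq0,\label{tame}\\
\|F'(U)\Xi(U)X-X\|_0&\leq C\eps^{-d}\|F(U)\|_d\|X\|_d,\label{defect}
\end{align}
for all smooth $X=(X_1,X_2,X_3)$ with the symmetries of $F$.
\end{proposition}

\begin{proof}
Pull back the operator $\cL$ of \eqref{lin} by $\chi$, replace $\bb$ by $\tilde\bb$, and transform back. Call the result $\tilde\cL$. The substitution $z=\sigma\cdot(v\circ\chi)$ turns $\tilde\cL$ into the operator of Lemma \ref{reg}, up to smooth positive factors. So $\tilde\cL$ is bijective on smooth odd functions, and $\tilde\cL^{-1}$ obeys an estimate of the form \eqref{tame}. Moreover,
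\begin{equation}\label{LL}
\|(\cL-\tilde\cL)v\|_l\leq C\|F_3(U)\|_{l+1}\|v\|_{l+2},\qquad l\leq3 .
\end{equation}
Denote by $F_3'[v,t]$ the derivative of $F_3$ with respect to $(\psi,\omega)$ in the direction $(v,t)$. It involves only first derivatives of $v$. Set
\[
v_*=-\tilde\cL^{-1}\p_\omega(F_1,F_2),\qquad \ell_*=\ell(F_3'[v_*,1]).
\]

We claim that $|\ell_*|\geq1/C$. Let a dot denote $\p_\eps$. Differentiate the relation $F(U_\eps;\mu_\eps)=O(\eps^{N+1})$, which holds on the fixed domains $D$ and $K$, and use \eqref{ball}. This gives
\[
F'(U)\dot U_\eps+\big(0,0,(0,2\mu\dot\mu_\eps r^2)\big)=O(\eps^d)\quad\text{in }C^3 .
\]
Also $\|F_3(U)\|_4=O(\eps^d)$. The first two components, together with \eqref{LL} and Lemma \ref{reg}, yield $\|\dot\psi_\eps-\dot\omega_\eps v_*\|_1=O(\eps^{d-8})$. Apply $\ell$ to the third component, and use \eqref{killing} and $\ell\circ\cK=0$. We get
\[
\dot\omega_\eps\ell_*+2\mu\dot\mu_\eps\,\ell(0,r^2)=O(\eps^{d-8}).
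\]
Since $\dot\omega_\eps\sim2\omega_2\eps$ and $\dot\mu_\eps\sim2\mu_2\eps$, the claim follows from \eqref{twist}.

Given $X$, put
\[
v_0=\tilde\cL^{-1}(X_1,X_2),\qquad t=\ell_*^{-1}\ell(X_3-F_3'[v_0,0]),\qquad v=v_0+tv_* .
\]
Then $\ell(X_3-F_3'[v,t])=0$. By \eqref{dioph} and Lemma \ref{Kinv}(2), we can solve $\cK\xi=X_3-F_3'[v,t]$ on $K_\mu$. Define
\[
\Xi(U)X=\big(v,\ t,\ E_\mu((D\chi)\xi)|_K\big).
\]
The last entry is tangent to $\p D$, because $\xi$ is tangent and $\chi$ preserves $\p D$.

The operator $\Xi(U)$ is built from a fixed number of operators satisfying estimates of the form \eqref{tame}. In each of them the loss of derivatives and the power of $\eps$ are independent of $\gamma,m,N,R$. So \eqref{tame} holds with an absolute $d$. By \eqref{LL} and \eqref{killing},
\[
\|F'(U)\Xi(U)X-X\|_0\leq C\|F_3(U)\|_1(\|v\|_2+\|\xi\|_1),
\]
which gives \eqref{defect} after a last increase of $d$.
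\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{iteration}

We use a Nash--Moser iteration and keep track of the powers of $\eps$. With $d$ from Proposition \ref{inverse}, fix
\[
L=100d^2,\qquad N=40d^2(L+2),\qquad t_0=\eps^{-d(L+2)},\qquad t_{j+1}=t_j^{3/2}.
\]
For small $\eps$, any fixed multiple of $\eps^{-d(l+1)}$ with $l\leq L$ is less than $t_0$. On the set \eqref{ball},
\begin{equation}\label{Fest}
\begin{gathered}
\|F(U)\|_l\leq C_l\|U\|_{l+2},\qquad \|F'(U)W\|_0\leq C\|W\|_2,\\
\|F(U+W)-F(U)-F'(U)W\|_0\leq C\|W\|_3^2 .
\end{gathered}
\end{equation}
Let $S_t$, $t\geq1$, be smoothing operators with
\[
\|S_tW\|_{l+i}\leq C_{l,i}\,t^i\|W\|_l,\qquad \|(1-S_t)W\|_l\leq C_{l,i}\,t^{-i}\|W\|_{l+i}.
\]
They are obtained by extension and mollification. To preserve the class of unknowns, we then average over the finite symmetry group and subtract from $P$ its trace on $r=R$. Both operations are projections bounded on every $C^l$.

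Starting from $U^0=U_\eps$, define
\[
W^j=\Xi(U^j)F(U^j),\qquad U^{j+1}=U^j-S_{t_j}W^j .
\]
We prove by induction that
\begin{equation}\label{ind}
\|U^j\|_L\leq t_j^{6d},\qquad \|F(U^j)\|_0\leq t_j^{-40d},\qquad \|U^{i+1}-U^i\|_d\leq t_i^{-30d}\quad(i<j).
\end{equation}
For $j=0$ this follows from Theorem \ref{approx}, since $t_0^{-40d}=\eps^N$.

Assume \eqref{ind}. The last inequality implies that $U^j$ satisfies \eqref{ball}. Interpolate $F(U^j)$ between $C^0$ and $C^{L-2}$. Since $46d\cdot2d<L-2$, we get $\|F(U^j)\|_{2d}\leq t_j^{1-40d}$. Then \eqref{tame} and \eqref{Fest} give
\[
\|W^j\|_d\leq t_j^{2-34d},\qquad \|W^j\|_{l-2d}\leq C_l\eps^{-d(l+1)}\|U^j\|_l\quad(l\geq2d).
\]
The first bound yields $\|U^{j+1}-U^j\|_d\leq t_j^{-30d}$. The second yields
\begin{equation}\label{high}
\|U^{j+1}\|_l\leq C_l\eps^{-d(l+1)}t_j^{2d}\|U^j\|_l ,
\end{equation}
and so $\|U^{j+1}\|_L\leq t_j^{8d+1}\leq t_{j+1}^{6d}$. Finally,
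\[
F(U^{j+1})=\big(F(U^j)-F'(U^j)W^j\big)+F'(U^j)(1-S_{t_j})W^j+O(\|W^j\|_3^2).
\]
By \eqref{defect} and \eqref{Fest},
\[
\|F(U^{j+1})\|_0\leq t_j^{3-80d}+t_j^{8d+3-L}+Ct_j^{4-68d}\leq t_j^{-60d}=t_{j+1}^{-40d}.
\]
This closes the induction.

Hence $U^j$ converges in $C^d$ to some $U=(\psi,\omega,Z)$ which satisfies \eqref{ball} and $F(U)=0$. For any fixed even $l\geq2d$, the factor in \eqref{high} is at most $t_j^{3d}$ when $j$ is large. Thus $\|U^j\|_l\leq C(l,\eps)t_j^{6d}$, and $\|U^{j+1}-U^j\|_l\leq C(l,\eps)t_j^{9d}$. Interpolation with the last bound in \eqref{ind} shows that $U^j$ converges in $C^{l/2}$. So $U$ is smooth.

In particular $(\psi,\omega)$ solves \eqref{pot}. Therefore $\Phi(r,\theta)=R^{-1}\psi(Rr,\theta)$ and $\Omega=R\omega$ solve Problem II. We take for $\cE$ the sufficiently small elements of the set in Proposition \ref{amp}. Properties (A) and (B) follow from \eqref{ball} and Theorem \ref{approx}.

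For (C), note that $|\bw|^2/c^2=r^2+O(\eps)$ in $C^1(\overline D)$. By the implicit function theorem the sonic set in $D$ is a smooth closed curve, within $O(\eps)$ of the circle $r=1$ in $C^1$. The relative flow is subsonic inside this curve and supersonic outside. On the curve $\bw=-\be_\theta+O(\eps)$, so $\bw$ is nowhere orthogonal to it. Scaling back to $\mathbb D$ completes the proof of Theorem \ref{main}. \qed

\end{document}
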